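\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bu}{\mathbf u}
\newcommand{\bbu}{\bar{\mathbf u}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\bV}{\mathbf V}
\newcommand{\bz}{\boldsymbol\zeta}
\newcommand{\bo}{\boldsymbol\omega}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
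\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\begin{document}

\title[Three dimensional steady Prandtl expansion]{Global validity of the three dimensional steady Prandtl expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We justify Prandtl's ansatz in Sobolev spaces for three dimensional steady Navier--Stokes flows with no symmetry. Consider a uniform stream over a flat wall with suction velocity $\sqrt\nu\,s(x,y)$, where $s\ge0$ is any smooth function equal to $1$ outside a bounded set. The wall may be impermeable on an arbitrarily large region. For small viscosity $\nu$, the unforced equations have a solution that is $O(\sqrt\nu)$ close to the Prandtl layer, uniformly in the half space. More generally, every attached layer without secondary flow, including the Blasius layer on a plate of any size, is a limit of steady Navier--Stokes flows. These flows are stable under three dimensional $H^1$ forces that are polynomially small in $\nu$. No smallness, monotonicity or analyticity of the layer is assumed.
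\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Prandtl \cite{Pr} predicted that a flow of small viscosity $\nu$ along a wall is inviscid outside a layer of thickness $\sqrt\nu$, and obeys a reduced system inside it. We study this prediction for the steady problem
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\bu^\nu\cdot\nabla\bu^\nu+\nabla p^\nu-\nu\Delta\bu^\nu=\bff^\nu,\quad \nabla\cdot\bu^\nu=0,\qquad (x,y,Z)\in\R^2\times\R_+,\\
&\bu^\nu|_{Z=0}=(0,0,-\sqrt\nu\,s(x,y)),\qquad \lim_{Z\to\infty}\bu^\nu=(1,0,-\sqrt\nu).
\end{aligned}\right.
\end{equation}
The suction has the size of the normal velocity in a Prandtl layer, so the wall is characteristic in the limit. Where $s=0$ it is the usual no-slip wall.

Put $\e=\sqrt\nu$ and $z=Z/\e$. We write velocities as $\bu=(\bu_h,\e w)=(u,v,\e w)$ and set
\[
\nabla_h=(\p_x,\p_y),\quad \nabla_\e=(\e\nabla_h,\p_z),\quad \Delta_\e=\nabla_\e\cdot\nabla_\e,\quad T_{\bu}=u\p_x+v\p_y+w\p_z .
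\]
Then \eqref{NS} becomes
\begin{equation}\label{NSe}
\left\{\begin{aligned}
&T_{\bu}\bu+\e^{-1}\nabla_\e p-\Delta_\e\bu=\bff,\quad \nabla_\e\cdot\bu=0,\\
&(u,v,w)|_{z=0}=(0,0,-s),\qquad \lim_{z\to\infty}(u,v,w)=(1,0,-1).
\end{aligned}\right.
\end{equation}
For a force $(F,0,0)$, its formal limit is the three dimensional steady Prandtl system
\begin{equation}\label{P}
\left\{\begin{aligned}
&(u\p_x+v\p_y+w\p_z-\p_z^2)(u,v)=(F,0),\quad u_x+v_y+w_z=0,\\
&(u,v,w)|_{z=0}=(0,0,-s),\qquad \lim_{z\to\infty}(u,v)=(1,0).
\end{aligned}\right.
\end{equation}
When $s\equiv1$ and there is no force, \eqref{NSe} is solved by the asymptotic suction profile
\[
\bu_*=(U_*,0,-\e),\qquad U_*(z)=1-e^{-z}.
\]

Throughout, $\|\cdot\|$ is the norm of $L^2(\R^3_+;dx\,dy\,dz)$. For $\mu_0\in(0,\frac12]$, let $\cS$ be the space of smooth functions $f$ on $\overline{\R^3_+}$ with $\|e^{\mu z}\p^\gamma f\|<\infty$ for all $\gamma$ and all $\mu<\mu_0$.

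\begin{definition}\label{attached}
An \emph{attached layer} is a pair $(U,s)$ such that, for some $\mu_0$ and some $\lambda_0>0$,
\[
s-1\in H^\infty(\R^2),\qquad U-U_*\in\cS,\qquad U|_{z=0}=0,\qquad U\ge\lambda_0U_* .
\]
Its normal velocity is $W=-s-\int_0^zU_x\,dz'$, and its force is $F=UU_x+WU_z-U_{zz}\in\cS$.
\end{definition}

Thus $(U,0,W)$ solves \eqref{P}. It has no secondary flow, but it may depend on $x$ and $y$ at order one, and it need not be monotone in $z$.

\subsection{Main results}

The first theorem concerns unforced flows with prescribed data.

\begin{theorem}\label{T1}
Let $s\ge0$ and $s-1\in C_c^\infty(\R^2)$. There is an attached layer $(U,s)$ with $F=0$. For all small $\nu$, problem \eqref{NS} with $\bff^\nu=0$ has a smooth solution such that
\begin{equation}\label{conv}
\begin{aligned}
&\sup_{x,y,Z}\big|\bu^\nu(x,y,Z)-\big(U(x,y,Z/\sqrt\nu),0,0\big)\big|\le C\sqrt\nu,\\
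&\sup_{x,y}\big|\nu\p_Z\bu^\nu_h(x,y,0)-\sqrt\nu\,\big(U_z(x,y,0),0\big)\big|\le C\nu .
\end{aligned}
\end{equation}
\end{theorem}

It is a case of a general stability theorem. Fix $\mu\in(0,\mu_0)$, write $\|f\|_{H^k_\e}=\sum_{j\le k}\|\nabla_\e^jf\|$, and set
\[
\|\bu\|_{\cX}=\|\bu\|_{H^3_\e}+\|e^{\mu z}\nabla_\e\times\bu\|_{H^2_\e},\qquad \|\bff\|_{\cY}=\|e^{\mu z}\bff\|_{H^1_\e}.
\]

\begin{theorem}\label{T2}
Let $(U,s)$ be any attached layer, with force $F$, and let $\mathbf G\in\cS^2$. There are $\e_0,C>0$ such that the following holds for $0<\e\le\e_0$.

\emph{(i)} Problem \eqref{NSe} with $\bff=(Fe_1+\e\mathbf G,0)$ has a smooth solution $\bu^\e$ with
\[
\|\bu^\e-(U,0,0)\|_{W^{1,\infty}_{x,y,z}(\R^3_+)}\le C\e .
\]

\emph{(ii)} If $\|\bg\|_{\cY}\le\e^{12}$, then \eqref{NSe} with force $\bff+\bg$ has exactly one solution $\bu$ with $\|\bu-\bu^\e\|_{\cX}\le\e^7$. It satisfies $\|\bu-\bu^\e\|_{\cX}\le C\e^{-4}\|\bg\|_{\cY}$.
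\end{theorem}

In particular, the theorem applies to impermeable plates of any size.

\begin{corollary}\label{C1}
Let $\Sigma=[0,L_1]\times[0,L_2]$. Let $(U_P,0,W_P)$ be a smooth solution of \eqref{P} with $F=0$ and $s=0$ for $(x,y)$ near $\Sigma$. Assume that $U_P>0$ for $z>0$, that $\p_zU_P|_{z=0}>0$, and that $U_P-1$ and all its derivatives are $O(e^{-\mu_0z})$. For small $\nu$ there is a smooth solution of the unforced Navier--Stokes equations in $\Sigma\times\R_+$ which vanishes on $Z=0$ and satisfies \eqref{conv} there, with $U=U_P$. It is the restriction of a flow with the stability property of Theorem \ref{T2}(ii).
\end{corollary}

The Blasius layer $U_P=f'(z/\sqrt{x+x_0})$, where $2f'''+ff''=0$, $f(0)=f'(0)=0$, $f'(\infty)=1$ and $x_0>0$, satisfies these assumptions for all $L_1,L_2$.

\begin{remark}
The Navier--Stokes flows above may carry a secondary flow of size $\sqrt\nu$ with an arbitrarily large constant, for instance through $\mathbf G$. Secondary flows of order one are not covered. They are expected to behave differently because of cross-flow instability \cite{GSW,LMWZ}, and we prove nothing about them. Suction outside a bounded set takes the place of inflow and outflow conditions. Uniqueness is only local, and the exponents in Theorem \ref{T2}(ii) are not meant to be optimal.
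\end{remark}

\subsection{Methodologies of the proof}

The main task is to invert the linearized Navier--Stokes operator with a polynomial loss in $\e$. There are three difficulties.

The first is the lift-up effect \cite{La}. A wave with frequencies $(\alpha,\beta)$ in $(x,y)$ has $u\sim\beta v/\alpha$. An estimate that treats $u$ and $v$ alike therefore loses a $y$ derivative, and there is no stream function to hide this loss. We estimate $w$ and $\p_x\bu$ at the same level, and never estimate $\p_y\bu$ without a factor $\e$. This is possible because, in the fourth order equation for $w$, the tangential velocity is differentiated only by $\p_x$ and $\nabla_\e$. We test that equation with the quotient $q=w/U$. For the suction profile the lower order terms combine into the positive quantity $\frac12\int e^{-z}|\nabla_\e q|^2$.

The second is the size of the layer. The remaining terms are large, but their coefficients are bounded by a function $c(x)\in L^2(\R)$. This suggests the Gronwall weight $\rho=\exp(-K\int_{-\infty}^xc^2)$. Such a weight is not compatible with the elliptic outer flow, which carries information upstream, and it produces errors of the wrong sign. We show that these errors involve only the outer normal velocity and the pressure. Suction confines the vorticity to the layer, and this makes both quantities small by a power of $\e$. Hence $K$ can be fixed first and $\e$ afterwards.

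The third is that $U$ vanishes at the wall while $W$ does not. Testing with $\p_x\bu$ controls only $\sqrt U\p_x\bu$, and the term $\int W\p_z\bu\cdot\p_x\bu$ then fails to be bounded by a logarithm. The identity $\p_z\bu=\bu/z+z\p_z(\bu/z)$ splits it into an exact $x$ derivative and a term controlled by Hardy's inequality.

Several ingredients are borrowed. The quotient by $U$ is central to the two dimensional works \cite{GI,GI2,GZ1,IM}, and the multiplier $\p_x\bu$ goes back to Guo and Nguyen \cite{GN}. The equation for $w$ is the Orr--Sommerfeld equation with variable coefficients. Confinement of vorticity near the wall was used by Maekawa \cite{Ma} in the unsteady problem.

\subsection{Existing literature}

In two dimensions the steady Prandtl equations were solved by Oleinik; see \cite{OS}. Convergence to the suction profile for constant suction is studied in \cite{LW}. The steady expansion was justified over a moving plate by Guo and Nguyen \cite{GN}. For a wall at rest it was justified near shear flows by G\'erard-Varet and Maekawa \cite{GM} (see also \cite{CWZ}), and on short intervals by Guo and Iyer \cite{GI} and by Gao and Zhang \cite{GZ1}. Longer intervals are considered in \cite{GZ2}, and Iyer and Masmoudi \cite{IM} treated the Blasius layer globally in $x$. Strong suction leads to a different regime; see \cite{TW} for unsteady flows and \cite{MWW} for steady flows in the half plane.

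In three dimensions, the solvability of the Prandtl system is one of the open problems of \cite{OS}. The unsteady system is well posed in Gevrey class $2$ \cite{LMY} and for flows without secondary flow \cite{LWY2}, and it is linearly ill posed in Sobolev spaces when secondary flow is present \cite{LWY1}. Shen, Wang and Yang \cite{SWY} studied three dimensional perturbations of two dimensional profiles, including Blasius, for the steady Prandtl system, with the theorem of Iyer and Masmoudi as a motivation. Their paper is the starting point of this one. We ask the corresponding question for the Navier--Stokes equations, and we do not use their theorem. The closest earlier result is the justification of the axisymmetric steady expansion by Guo, Li, Ma and Zhang \cite{GLMZ}. We know of no previous justification of the steady Prandtl expansion in Sobolev spaces without symmetry.

Section \ref{s2} reduces the main results to three propositions. Sections \ref{s3}--\ref{s6} prove the one on the linearized Navier--Stokes system. The other two concern the Prandtl equations and are proved in the Appendix.

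\section{Reduction of the main results}\label{s2}

\subsection{Background flows and linearization}

We write the vorticity as
\[
\bo=\nabla_\e\times\bu=(-\zeta_2,\zeta_1,\e\xi),\qquad \bz=\p_z\bu_h-\e^2\nabla_hw,\qquad \xi=v_x-u_y .
\]
Let $\cB$ be the space of smooth functions all of whose derivatives lie in $L^2(\R^2_{x,y};L^\infty_z)$.

\begin{definition}
Let $(U,s)$ be an attached layer. A family of divergence free fields $\bbu=(Ue_1+\e\bV,\e\bar w)$, $0<\e\le1$, is \emph{admissible} if $\bV|_{z=0}=0$ and, uniformly in $\e$,
\begin{itemize}
\item $\bV$ and $\bar w+1$ are bounded in $\cB$;
\item $\bV_z-\e\nabla_h\bar w$ and $\nabla_h\times\bV$ are bounded in $\cS$.
\end{itemize}
\end{definition}

The second condition says that the vorticity of $\bbu$ is confined to the layer. The linearized system is
\begin{equation}\label{lin}
T_{\bbu}\bu+T_{\bu}\bbu+\e^{-1}\nabla_\e p-\Delta_\e\bu=\bff,\qquad \nabla_\e\cdot\bu=0,\qquad \bu|_{z=0}=0 .
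\end{equation}
With $B=p+\bbu\cdot\bu$, the left side of the first equation equals
\[
\cL(\bu,B)=\e^{-1}\big(\bo\times\bbu+\bar\bo\times\bu+\nabla_\e B\big)+\nabla_\e\times\bo .
\]
Let $\cX$ be the space of divergence free fields with $\bu|_{z=0}=0$ and $\|\bu\|_{\cX}<\infty$. Let $\cY=e^{-\mu z}H^1$ and $\Pi=e^{-\mu z}H^2$. Then $\cL:\cX\times\Pi\to\cY$ is bounded for each $\e$.

\begin{proposition}\label{Plin}
For an admissible family and small $\e$, the operator $\cL$ is an isomorphism, and $\|\bu\|_{\cX}\le C\e^{-4}\|\cL(\bu,B)\|_{\cY}$.
\end{proposition}

\begin{proposition}\label{Papp}
In the setting of Theorem \ref{T2} there is an admissible family $\bbu$ that satisfies the boundary conditions of \eqref{NSe}, and a pressure $\bar p$, such that the residual
\[
\mathbf e=T_{\bbu}\bbu+\e^{-1}\nabla_\e\bar p-\Delta_\e\bbu-(Fe_1+\e\mathbf G,0)
\]
is $O(\e^{13})$ in $\cS^3$.
\end{proposition}

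\begin{proposition}\label{Ppr}
If $s\ge0$ and $s-1\in C_c^\infty(\R^2)$, there is an attached layer $(U,s)$ with $F=0$.
\end{proposition}

\subsection{From the propositions to the theorems}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $\bbu$ from Proposition \ref{Papp} and let $\bu\in\cX$. The field $\bbu+\bu$ solves \eqref{NSe} with force $\bff+\bg$ if and only if
\begin{equation}\label{fix}
\cL(\bu,B)=\bg-\mathbf e-\e^{-1}\bo\times\bu
\end{equation}
for some $B$. The equation gives $\nabla_\e B\in\cY$, so $B\in\Pi$ after subtracting a constant.

Sobolev's inequality in the variables $(x/\e,y/\e,z)$ gives $\|\bu\|_\infty+\|\nabla_\e\bu\|_\infty\le C\e^{-1}\|\bu\|_{\cX}$. Hence
\[
\|\e^{-1}\bo\times\bu'\|_{\cY}\le C\e^{-2}\|\bu\|_{\cX}\|\bu'\|_{\cX}.
\]
By Proposition \ref{Plin}, the map defined by \eqref{fix} has Lipschitz constant $O(\e)$ on the ball $\|\bu\|_{\cX}\le2\e^7$. It sends $0$ to a point of norm $O(\e^8)$. So it has a unique fixed point $\bu[\bg]$ in this ball, and
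\[
\|\bu[0]\|_{\cX}\le C\e^9,\qquad \|\bu[\bg]-\bu[0]\|_{\cX}\le C\e^{-4}\|\bg\|_{\cY}.
\]
Set $\bu^\e=\bbu+\bu[0]$, which is smooth by elliptic regularity. Then (ii) holds. Part (i) follows from admissibility and $\|\bu[0]\|_{W^{1,\infty}}\le C\e^7$.
\end{proof}

Theorem \ref{T1} follows from Proposition \ref{Ppr} and Theorem \ref{T2}(i) with $\mathbf G=0$. For Corollary \ref{C1}, take a cutoff $0\le\chi(x,y)\le1$ that equals $1$ near $\Sigma$ and has compact support in the region where $U_P$ is defined. Then $U=\chi U_P+(1-\chi)U_*$ and $s=1-\chi$ form an attached layer, with $F=0$ and $s=0$ over $\Sigma$. Apply Theorem \ref{T2} with $\mathbf G=0$.

\section{The weight and the outer flow}\label{s3}

In Sections \ref{s3}--\ref{s6}, $(\bu,B)\in\cX\times\Pi$ solves \eqref{lin} with $p=B-\bbu\cdot\bu\in H^2$. We write $\nabla,\Delta$ for $\nabla_\e,\Delta_\e$. The operator $\nabla_h$ carries no factor $\e$.

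\subsection{The weight}

Fix $\mu_1\in(\mu,\mu_0)$ and put $\ell=e^{-\mu_1z}$. There is a smooth function $c(x)>0$ with
\[
\|c\|_{L^2}+\|c\|_{L^\infty}\le C,\qquad |c'|\le Cc,
\]
such that, for $|\gamma|\le5$,
\begin{equation}\label{c}
\begin{aligned}
|\p^\gamma\bV|+|\p^\gamma(\bar w+1)|&\le c,\\
|\p^\gamma(U-U_*)|+|\p^\gamma(\bV_z-\e\nabla_h\bar w)|+|\p^\gamma\nabla_h\times\bV|&\le c\,\ell .
\end{aligned}
\end{equation}
Indeed, divide the second line by $\ell$, and let $c_1(x)$ be the supremum of the left sides over $[x-1,x+1]\times\R\times\R_+$. By Sobolev's inequality $c_1$ is bounded in $L^2\cap L^\infty$. Take $c=C(c_1+e^{-|x|})*e^{-\sqrt{1+x^2}}$. The function $c$ may depend on $\e$, but its bounds do not.

Since $\bar w_z=-U_x-\e\nabla_h\cdot\bV$, and $\bV$ and $U$ vanish at the wall,
\begin{equation}\label{coef}
\begin{gathered}
|\bV|\le CcU,\qquad |\nabla_hU|\le Cc\,\ell U,\qquad |\nabla\bar w_z|\le Cc(\ell+\e^2),\\
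|\nabla\bV|+|\nabla\bar w|+|\nabla\nabla_h\bar w|\le Cc(\ell+\e).
\end{gathered}
\end{equation}
For a large constant $K$, set
\[
\rho(x)=\exp\Big(-K\int_{-\infty}^xc^2\Big),\qquad \|f\|_\rho=\|\sqrt\rho f\| .
\]
Constants denoted by $C$ are independent of $K$ and $\e$. Those denoted by $C_K$ may depend on $K$. We have $C_K^{-1}\le\rho\le1$, $\rho'=-Kc^2\rho$ and $|\rho''|\le C_Kc^2$.

\subsection{Norms}

Since $w\in H^3$ and $w=w_z=0$ at the wall, the quotient
\[
q=w/U
\]
belongs to $H^2$ and vanishes at the wall. Define
\begin{align*}
\cD^2&=\|\sqrt U\nabla^2q\|_\rho^2+\|e^{-z/2}\nabla q\|_\rho^2,\qquad \cH=\|cU\nabla q\|_\rho,\qquad \cJ=\|e^{\mu z}\bz\|,\\
\cE^2&=\|\nabla\bu\|_\rho^2+\|\sqrt U\bu_x\|_\rho^2+\|\nabla^2\bu\|_\rho^2+\|\e^{-1}\nabla p\|_\rho^2,
\end{align*}
and $\cN=\cD+\cH+\cE+\cJ$. The symbol $\cR$ stands for any quantity with
\[
|\cR|\le C_K\big(\e^{1/8}\cN^2+\e^{-3}\|\bff\|_{\cY}^2\big).
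\]
In particular $\e^{-1}\cN\|\bff\|_{\cY}=\cR$.

We use three forms of Hardy's inequality on $\R_+$:
\[
\|g/(1+z)\|\le C\big(\|\sqrt Ug_z\|+\|e^{-z/2}g\|\big),\qquad \|g\|\le\delta\|\sqrt Ug_z\|+C_\delta\|Ug\|\quad(\delta>0),
\]
and $\|g/z\|\le2\|g_z\|$ if $g(0)=0$. For each fixed $a>0$ they give
\begin{gather}
\|\nabla^2w\|_\rho+\big\|e^{-az}(|q|+|\nabla q|+|w|+|\nabla w|)\big\|_\rho\le C\cD,\label{H1}\\
\|c\nabla q\|_\rho\le\delta\cD+C_\delta\cH .\label{H2}
\end{gather}

\subsection{Smallness of the outer flow}

Let $\Lambda=|\nabla_h|$ and $P_t=e^{-\e t\Lambda}$. Given a horizontal field $\ba$ and a function $s_0(x,y)$, put $d=\nabla_h\cdot\ba$ and
\begin{equation}\label{BS}
\begin{aligned}
\bb&=\e\nabla_h\Lambda^{-1}\Big(P_zs_0+\frac12\int_0^\infty\big(P_{|z-z'|}+P_{z+z'}\big)d(z')\,dz'\Big),\\
w^\circ&=-P_zs_0-\frac12\int_0^\infty\big(\operatorname{sgn}(z-z')P_{|z-z'|}+P_{z+z'}\big)d(z')\,dz' .
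\end{aligned}
\end{equation}
Direct differentiation shows that
\begin{equation}\label{BS2}
\bb_z=\e^2\nabla_hw^\circ,\quad \nabla_h\times\bb=0,\quad \nabla_h\cdot(\ba+\bb)+w^\circ_z=0,\quad w^\circ|_{z=0}=-s_0 .
\end{equation}

\begin{lemma}\label{Lsmall}
It holds that $\|\bu\|\le C\cJ$ and
\[
\|c\,\e q\|+\|c\,p\|\le C_K\big(\e^{1/4}\cN+\e^{-1/4}\|\bff\|_{\cY}\big).
\]
\end{lemma}

\begin{proof}
Let $\|\cdot\|_{-1}$ be the norm of $L^2_zH^{-1}_{x,y}$.

\emph{Step 1. The velocity.} Put $\ba=-\int_z^\infty\bz\,dz'$ and $\bb=\bu_h-\ba$, so that $\|e^{\mu z}\ba\|\le C\cJ$. Then $\bb_z=\e^2\nabla_hw$. Thus $\nabla_h\times\bb$ is independent of $z$ and square integrable, hence zero. So $(\bb,w)$ solves \eqref{BS2} with $s_0=0$. The homogeneous problem has no nonzero $L^2$ solution, and therefore $(\bb,w)$ is given by \eqref{BS}.

At horizontal frequency $k$, with $\kappa=\e|k|$, the kernel of $\ba\mapsto(\bb,\e w)$ is bounded by $C\kappa e^{-\kappa|z-z'|}$. Its norm is at most $C$ on $L^2_z$, and at most $C\kappa^{1/2}$ from $L^1_z$ to $L^2_z$. Hence
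\begin{equation}\label{neg1}
\|\bu\|\le C\cJ,\qquad \|(\bb,\e w)\|_{-1}\le C\e^{1/2}\cJ .
\end{equation}

\emph{Step 2. The pressure.} Put $\tilde p=p+\bbu_h\cdot\bb+\e^2\bar ww\in L^2$. The third equation of \eqref{lin} and the identity $\Delta w=-\nabla_h\cdot\bz$ give
\[
\tilde p_z=\bar\bz\cdot\bb-\e^2\ba\cdot\nabla_h\bar w-\e^2\nabla_h\cdot\bz+\e f_3 .
\]
Since $|\bar\bz|+|\nabla_h\bar\bz|\le C\ell$, each term decays exponentially in $z$. Integrating from infinity and using \eqref{neg1}, we get
\begin{equation}\label{neg2}
\|p\|_{-1}\le C\e^{1/2}\cJ+C\|\bff\|_{\cY}.
\end{equation}

\emph{Step 3. Interpolation.} For any $g$, we have $\|cg\|^2\le\|g\|_{-1}\|c^2g\|_{L^2_zH^1_{x,y}}$. Therefore
\[
\|cg\|^2\le C\|g\|_{-1}\big(\|g\|_{-1}+\|c\nabla_hg\|\big).
\]
Take $g=\e w$ and $g=p$. In both cases $\|c\nabla_hg\|\le C_K\cN$, so \eqref{neg1} and \eqref{neg2} give the stated bound for $c\,\e w$ and $c\,p$. Finally $|q|\le C(|w|+\ell|q|)$, and \eqref{H1} completes the proof.
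\end{proof}

\section{Estimates on the normal velocity}\label{s4}

\begin{lemma}\label{Lw}
It holds that $\cD^2+K\cH^2\le C(\cD+\cE)\|c\nabla q\|_\rho+\cR$.
\end{lemma}

\begin{proof}
Call a quantity \emph{acceptable} if it is bounded by $C(\cD+\cE)\|c\nabla q\|_\rho+\cR$. Let $\varphi=\rho q$. Then $\nabla\varphi=\rho\nabla q+\e\rho'q\,e_1$. By Lemma \ref{Lsmall},
\begin{equation}\label{acc}
\int c\,|g|\,|\nabla\varphi|\quad\text{is acceptable whenever}\quad \|g\|_\rho\le C(\cD+\cE+\e\cN).
\end{equation}

\emph{Step 1. The equation for $w$.} The third component of \eqref{lin} and the divergence of \eqref{lin} read
\[
T_{\bbu}w+T_{\bu}\bar w-\Delta w+\e^{-2}p_z=\e^{-1}f_3,\qquad \e^{-2}\Delta p=-2Q+\e^{-1}\nabla\cdot\bff,
\]
where
\[
Q=\operatorname{tr}(\nabla_h\bbu_h\nabla_h\bu_h)+\p_z\bbu_h\cdot\nabla_hw+\nabla_h\bar w\cdot\p_z\bu_h+\bar w_zw_z .
\]
Apply $\nabla$ to the first equation and pair it with $\nabla\varphi$. Since $\varphi$ vanishes at the wall, $\int\nabla p_z\cdot\nabla\varphi=\int\Delta p\,\varphi_z$. We obtain
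\begin{equation}\label{OS}
I_1+I_2+I_3=\e^{-1}\int\big(\nabla f_3\cdot\nabla\varphi-\varphi_z\nabla\cdot\bff\big)=\cR,
\end{equation}
where the last equality uses \eqref{H1}, and
\begin{align*}
I_1&=\int\nabla(Uw_x)\cdot\nabla\varphi-2U_zw_x\varphi_z,\qquad\quad I_2=-\int\nabla(\Delta w+w_z)\cdot\nabla\varphi,\\
I_3&=\int\nabla\big(\e\bV\cdot\nabla_hw+(\bar w+1)w_z+T_{\bu}\bar w\big)\cdot\nabla\varphi-2(Q-U_zw_x)\varphi_z .
\end{align*}

\emph{Step 2. The term $I_3$.} Because $\bbu_h=Ue_1+\e\bV$,
\[
\operatorname{tr}(\nabla_h\bbu_h\nabla_h\bu_h)=\nabla_hU\cdot\p_x\bu_h+O(c|\nabla\bu|).
\]
No derivative $\p_y\bu_h$ occurs without a factor $\e$. Use \eqref{c}, \eqref{coef}, and the bounds $\e|w|\le|\bu|$, $\e|\nabla w|\le|\nabla\bu|$. The integrand of $I_3$ is then at most $Cc\,g|\nabla\varphi|$, with
\[
g=|\nabla^2w|+\ell\big(|w|+|\nabla w|+|\bu|\big)+|\nabla\bu|+U|\bu_x|+\e|\bu| .
\]
By \eqref{H1}, Hardy's inequality and $\|\bu\|\le C\cJ$, this $g$ satisfies the condition in \eqref{acc}. So $I_3$ is acceptable.

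\emph{Step 3. The term $I_1$.} We have
\[
(Uw_x)_z-2U_zw_x=U^2q_{xz}+U^2\big(qU_x/U\big)_z,\qquad Uw_x=U^2q_x+UU_xq .
\]
The terms containing a horizontal derivative of $U$ are acceptable by \eqref{acc}. Up to such terms,
\[
I_1=\int\rho U^2\nabla q_x\cdot\nabla q+\e^2\int\rho'U^2q_{xx}q .
\]
The first integral is $\frac K2\cH^2$ plus an acceptable term. The second equals
\[
K\|cU\e q_x\|_\rho^2-\e^2\int(\rho'U^2)_xq_xq\ \ge\ -C_K\|c\nabla q\|\,\|c\,\e q\|=\cR,
\]
by Lemma \ref{Lsmall}. Hence $I_1\ge\frac K2\cH^2$ up to acceptable terms.

\emph{Step 4. The term $I_2$.} A term in which a derivative falls on $\rho$ is bounded by
\[
C_K\cN\big(\e\cN+\|c\,\e q\|\big)=\cR .
\]
We omit such terms. At the wall, $\nabla_hq=0$ and $w_{zz}=2U_zq_z$. Hence
\[
-\int\nabla\Delta w\cdot\nabla\varphi=\int\rho\,\nabla^2w:\nabla^2q+2\int_{z=0}\rho U_zq_z^2 .
\]
Since $w=Uq$,
\[
\nabla^2w:\nabla^2q=U|\nabla^2q|^2+\nabla U\cdot\nabla|\nabla q|^2+q\,\nabla^2U:\nabla^2q .
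\]
Integrating the last two terms by parts gives
\begin{align*}
-\int\nabla\Delta w\cdot\nabla\varphi={}&\|\sqrt U\nabla^2q\|_\rho^2+\int_{z=0}\rho U_zq_z^2\\
&-\int\rho\Big(\Delta U|\nabla q|^2+\nabla^2U(\nabla q,\nabla q)+q\nabla\Delta U\cdot\nabla q\Big).
\end{align*}
In the same way,
\[
-\int\nabla w_z\cdot\nabla\varphi=-\int\rho\Big(\frac12U_z|\nabla q|^2+q_z\nabla U\cdot\nabla q+q\nabla U_z\cdot\nabla q\Big).
\]
In the two brackets we may replace $U$ by $U_*$, with an acceptable error. Their sum then becomes
\[
e^{-z}\big(-|\nabla q|^2-q_z^2+qq_z\big)+e^{-z}\Big(\frac12|\nabla q|^2+q_z^2-qq_z\Big)=-\frac12e^{-z}|\nabla q|^2 .
\]
Thus, up to acceptable terms,
\begin{equation}\label{I2}
I_2=\|\sqrt U\nabla^2q\|_\rho^2+\frac12\|e^{-z/2}\nabla q\|_\rho^2+\int_{z=0}\rho U_zq_z^2\ \ge\ \frac12\cD^2 .
\end{equation}
Inserting Steps 2--4 in \eqref{OS} proves the lemma.
\end{proof}

\section{Estimates on the tangential velocity and the vorticity}\label{s5}

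\subsection{The velocity}

We use the Stokes estimate in the half space \cite[Section IV.3]{Ga}. If $j\in\{0,1\}$, $\mathbf v\in H^{j+2}\cap H^1_0$ and $\pi\in H^{j+1}$, then
\begin{equation}\label{Stokes}
\|\nabla^{j+2}\mathbf v\|+\|\nabla^{j+1}\pi\|\le C\big(\|\nabla^j(\nabla\pi-\Delta\mathbf v)\|+\|\nabla^{j+1}\nabla\cdot\mathbf v\|\big).
\end{equation}
The constant is independent of $\e$, as one sees in the variables $(x/\e,y/\e,z)$.

\begin{lemma}\label{Lu}
If $K$ is large and $\e$ is small, then $\cE^2\le C\cD^2+\cR$.
\end{lemma}

\begin{proof}
By \eqref{c} and \eqref{coef}, $\bar u\ge U/2$ for small $\e$, and
\begin{equation}\label{stretch}
|T_{\bu}\bbu|\le C\big(\ell|w|+c\,\ell U|\bu|+\e|\bu|\big).
\end{equation}

\emph{Step 1. The multiplier $\rho\bu$.} The pressure contributes $-\int\rho'pu$, which is $\cR$ by Lemma \ref{Lsmall}. The terms $\e^2\int\rho''|\bu|^2$, $\e\|\bu\|^2$ and $\int\rho\,\bff\cdot\bu$ are also $\cR$. Using \eqref{stretch}, \eqref{H1} and $\|\bu/z\|_\rho\le2\|\bu_z\|_\rho$, we get
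\[
\|\nabla\bu\|_\rho^2+\frac K4\|c\sqrt U\bu\|_\rho^2\le C\big(\cD+\|c\sqrt U\bu\|_\rho\big)\|\bu_z\|_\rho+\cR .
\]
For large $K$ this gives
\begin{equation}\label{E1}
\|\nabla\bu\|_\rho^2\le C\cD^2+\cR .
\end{equation}

\emph{Step 2. Second derivatives and pressure.} Write \eqref{lin} as
\begin{equation}\label{lin2}
U\bu_x+\bar w\bu_z+\e^{-1}\nabla p-\Delta\bu=\bff+\mathbf r,\qquad \mathbf r=-\e\bV\cdot\nabla_h\bu-T_{\bu}\bbu .
\end{equation}
By \eqref{coef}, \eqref{stretch}, \eqref{E1} and Hardy's inequality,
\begin{equation}\label{r}
\|\mathbf r/\sqrt U\|_\rho^2\le C\cD^2+\cR .
\end{equation}
Put $A=\|\sqrt U\bu_x\|_\rho$. Apply \eqref{Stokes} with $j=0$ to $(\sqrt\rho\,\bu,\e^{-1}\sqrt\rho\,p)$. The commutators are bounded by $C_K(c|p|+\e|\bu|+\e|\nabla\bu|)$, so their squared norms are $\cR$. Hence
\begin{equation}\label{E2}
\|\nabla^2\bu\|_\rho^2+\|\e^{-1}\nabla p\|_\rho^2\le CA^2+C\cD^2+\cR .
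\end{equation}

\emph{Step 3. The multiplier $\rho\bu_x$.} From \eqref{lin2},
\begin{equation}\label{ux}
\begin{aligned}
A^2+\frac K2\|c\nabla\bu\|_\rho^2={}&K\|c\,\e\bu_x\|_\rho^2+\int\rho'pu_x+\int\rho\,\bff\cdot\bu_x\\
&+\int\rho\,\mathbf r\cdot\bu_x-\int\rho\bar w\,\bu_z\cdot\bu_x .
\end{aligned}
\end{equation}
The first three terms on the right are $\cR$. To see this, split at $z=\e^{1/4}$ and use Poincar\'e's inequality below that height. This gives
\[
\|\e\bu_x\|^2\le C\e^{7/4}\|\sqrt U\bu_x\|^2+\e^{1/2}\|\nabla^2\bu\|^2=\cR .
\]
In the pressure term, integrate by parts in $x$ in the region $z<\e^{1/4}$. By Lemma \ref{Lsmall},
\[
\Big|\int\rho'pu_x\Big|\le C_K\e^{-1/8}\|cp\|A+C_K\e^{1/4}\big(\|cp\|+\|p_x\|\big)\|u_z\|=\cR .
\]
The force term is at most $\e^{-1}\|\bff\|\,\|\nabla\bu\|=\cR$. By \eqref{r}, the fourth term is at most $\frac14A^2+C\cD^2+\cR$.

For the last term, fix a small $\theta>0$. The region $z>\theta$ contributes at most $C_\theta\|\bu_z\|_\rho A$. In the region $z<\theta$, write $\bu_z=\bu/z+z(\bu/z)_z$. Since $(\bu/z)_z=z^{-2}\int_0^zz'\bu_{zz}\,dz'$, Hardy's inequality gives $\|(\bu/z)_z\|_\rho\le\|\bu_{zz}\|_\rho$. Therefore
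\[
\Big|\int_{z<\theta}\rho\bar w\,z(\bu/z)_z\cdot\bu_x\Big|\le C\theta^{1/2}\|\bu_{zz}\|_\rho A .
\]
The other part is an exact derivative in $x$:
\[
\Big|\int_{z<\theta}\rho\bar w\,\frac{\bu\cdot\bu_x}{z}\Big|=\frac12\Big|\int_{z<\theta}(\rho\bar w)_x\frac{|\bu|^2}z\Big|\le C\theta\big(K\|c\bu_z\|_\rho^2+\|\bu_z\|_\rho^2\big).
\]
Choose $\theta$ small, independently of $K$. Then \eqref{E1}, \eqref{E2} and \eqref{ux} give $A^2\le C\cD^2+\cR$. Together with \eqref{E1} and \eqref{E2}, this proves the lemma.
\end{proof}

\subsection{The vorticity}

\begin{lemma}\label{Lz}
If $K$ is large and $\e$ is small depending on $K$, then
\[
\cJ+\|e^{\mu z}\nabla\bz\|+\|e^{\mu z}\e\xi\|\le C_K\big(\cD+\cE+\|\bff\|_{\cY}\big).
\]
\end{lemma}

\begin{proof}
Apply $\p_z$ to the horizontal part of \eqref{lin} and subtract $\e\nabla_h$ of the third component. With $\nabla_h^\perp=(-\p_y,\p_x)$,
\begin{equation}\label{zeta}
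T_{\bbu}\bz-\Delta\bz+\bar w_z\bz+\bz\cdot\nabla_h\bbu_h+\e^2\xi\nabla_h^\perp\bar w=\mathbf S,
\end{equation}
where
\[
\mathbf S=-T_{\bu}\bar\bz-w_z\bar\bz-\bar\bz\cdot\nabla_h\bu_h-\e^2\bar\xi\nabla_h^\perp w+\p_z\bff_h-\e\nabla_hf_3 .
\]
We have $\bar\bz=U_ze_1+O(\e\ell)$, so
\[
|\mathbf S|\le C\ell\big(|\bu|+|w|+|\nabla w|+|\bu_x|+|\nabla\bu|\big)+C|\nabla\bff| .
\]
Let $m=\chi(z)e^{\mu z}$, where $\chi$ is smooth and nondecreasing, $\chi=0$ on $[0,1]$, and $\chi=1$ on $[2,\infty)$. Since $\mu<\mu_1$, \eqref{H1} and Hardy's inequality give
\[
\|m\mathbf S\|\le C_K(\cD+\cE+\|\bff\|_{\cY}).
\]
Moreover $\xi=-\int_z^\infty\nabla_h\times\bz\,dz'$, so $\|m\,\e\xi\|_\rho\le C\|m\nabla\bz\|_\rho$.

Test \eqref{zeta} with $\rho m^2\bz$ and use $|\bar w+1|\le c$. The terms containing derivatives of $\chi$ are bounded by $C_K\cE^2$. We obtain
\[
\frac12\|m\nabla\bz\|_\rho^2+\int\rho m^2\Big(\mu-2\mu^2+\frac K4c^2U-Cc-C_K\e^2\Big)|\bz|^2\le\|m\mathbf S\|\,\|m\bz\|+C_K\cE^2 .
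\]
Here $\mu-2\mu^2>0$, and $U$ is bounded below on the support of $m$. So the bracket is at least $\frac12(\mu-2\mu^2)$ when $K$ is large and $\e$ is small. In the region $z\le2$, the norms of $\bz$ and $\nabla\bz$ are bounded by $C_K\cE$. The bound on $\xi$ follows from its integral formula.
\end{proof}

\section{Solvability of the linearized system}\label{s6}

\begin{proof}[Proof of Proposition \ref{Plin}]
\emph{Step 1. Closing the estimates.} Lemmas \ref{Lw} and \ref{Lu}, together with \eqref{H2}, give
\[
\cD^2+\cE^2+K\cH^2\le C(\cD+\cE)(\delta\cD+C_\delta\cH)+\cR .
\]
Choose $\delta$ small and then fix $K$ large. This gives $\cD^2+\cE^2+\cH^2\le\cR$, and Lemma \ref{Lz} yields $\cN^2\le\cR$. Now take $\e$ small, so that the term $C_K\e^{1/8}\cN^2$ is absorbed. By Lemmas \ref{Lsmall} and \ref{Lz},
\begin{equation}\label{low}
\|\bu\|_{H^2_\e}+\|e^{\mu z}\bo\|\le C\e^{-3/2}\|\bff\|_{\cY}.
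\end{equation}

\emph{Step 2. Higher derivatives.} Estimate \eqref{Stokes} with $j=1$ gives
\[
\|\nabla^3\bu\|\le C\big(\e^{-1}\|\bu\|_{H^2_\e}+\|\bff\|_{\cY}\big).
\]
The curl of $\cL(\bu,B)=\bff$ is
\begin{equation}\label{curl}
\Delta\bo=\e^{-1}\nabla\times(\bo\times\bbu+\bar\bo\times\bu)-\nabla\times\bff .
\end{equation}
With $m$ as in Lemma \ref{Lz}, it follows that
\[
\|m\bo\|_{H^2_\e}\le C\e^{-1}\big(\|m\bo\|_{H^1_\e}+\|\bu\|_{H^2_\e}\big)+C\|\bff\|_{\cY}.
\]
Interpolating $H^1_\e$ between $L^2$ and $H^2_\e$ and using \eqref{low}, we get
\[
\|\bu\|_{\cX}\le C\e^{-7/2}\|\bff\|_{\cY}.
\]
The equation then bounds $\nabla B$ in $\cY$, and hence $B$ in $\Pi$.

\emph{Step 3. Surjectivity.} The families $(1-t)\bu_*+t\bbu$, $0\le t\le1$, are admissible with uniform bounds. So Steps 1 and 2 hold uniformly in $t$. By the method of continuity it suffices to treat $\bbu=\bu_*$. Since the range is closed, we may also assume that the horizontal Fourier transform of $\bff$ has compact support in $\{k\ne0\}$.

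Fix $k=(\alpha,\beta)\neq0$ and put $\kappa=\e|k|$. System \eqref{lin} is then a system of ordinary differential equations in $z$. On divergence free fields in $H^1_0(\R_+)$, the form of $i\alpha+\kappa^2-\p_z-\p_z^2$ is coercive. The remaining terms have the coefficient $e^{-z}$ and are compact. So the Fredholm alternative applies.

For a solution of the homogeneous system, repeat the computation of Lemma \ref{Lw} for this single mode, with $\rho=1$ and $U=U_*$, and take real parts. Then $I_1=I_3=0$, and \eqref{I2} holds with no error. Hence $w=0$. The energy identity then gives $\bu=0$.

Thus there is a unique solution in $H^3(\R_+)$, with bounds locally uniform in $k\ne0$. By \eqref{curl}, its vorticity satisfies
\[
(i\alpha+\kappa^2-\p_z-\p_z^2)\hat\bo\in e^{-\mu z}L^2(\R_+).
\]
One characteristic root of this operator has positive real part, and the other has real part below $-1$. Since $\hat\bo\in L^2$, it follows that $\hat\bo\in e^{-\mu z}H^2$. The equation gives $\hat B\in e^{-\mu z}H^2$. Inverting the Fourier transform yields a solution in $\cX\times\Pi$.
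\end{proof}

\section{Appendix}

We solve the linearized Prandtl system, use it to construct the approximate solution, and then construct the layer over a porous wall.

\subsection{The linearized Prandtl system}

\begin{lemma}\label{LP}
Let $(U,s)$ be an attached layer, $\mathbf F\in\cS^2$ and $\mathbf h\in H^\infty(\R^2)^2$. There is $\ba\in\cS^2$ with $\ba|_{z=0}=\mathbf h$ and
\begin{equation}\label{LPe}
U\ba_x+W\ba_z-\ba_{zz}+\Big(\ba\cdot\nabla_hU-U_z\int_0^z\nabla_h\cdot\ba\,dz'\Big)e_1=\mathbf F .
\end{equation}
\end{lemma}

\begin{proof}
Subtracting $e^{-z}\mathbf h$, we may take $\mathbf h=0$. Write $\ba=(u,v)$. The equation for $v$ does not involve $u$. So it suffices to solve, for $f\in\cS$ and zero boundary values,
\begin{gather}
Uv_x+Wv_z-v_{zz}=f,\label{Lv}\\
Uu_x+Wu_z+U_xu-U_z\int_0^zu_x\,dz'-u_{zz}=f.\label{Luu}
\end{gather}
Fix any $\mu\in(0,\mu_0)$, and put $m=e^{2\mu z}$ and $\mu_*=\mu-2\mu^2>0$. Define $\ell$, $c$ and $\rho$ as in Section \ref{s3}, with $c$ bounding $W+1$ and the derivatives of $(U-U_*)/\ell$.

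\emph{Step 1. Coercivity.} For smooth compactly supported $v$, the left side of \eqref{Lv} tested with $\rho mv$ is at least
\[
\int\rho m\Big(v_z^2+\Big(\mu_*+\frac K2c^2U-Cc\Big)v^2\Big).
\]
By Poincar\'e's inequality near the wall, this controls $\int m(v_z^2+v^2)$ when $K$ is large.

In \eqref{Luu}, put $\int_0^zu\,dz'=U\int_0^z\eta\,dz'$. The equation becomes
\begin{equation}\label{eta}
U^2\eta_x-U\eta_{zz}-(3U_z-WU)\eta_z+b\,\eta+F_z\int_0^z\eta\,dz'=f,
\end{equation}
where $b=2WU_z-3U_{zz}+2UU_x=e^{-z}+O(c)$ and $F_z=O(c\,\ell)$. Let $\cV$ be the space with squared norm $\int_0^\infty m(U_*^2\eta_z^2+\eta^2)\,dz$. The space $C_c^\infty(0,\infty)$ is dense in $\cV$. Tested against $Um\phi$, the terms of \eqref{eta} other than the first define a bounded bilinear form on $\cV$.

Take $\phi=\rho\eta$ and integrate by parts. The local terms give
\[
\int\rho m\Big[U^2\eta_z^2+\Big(\frac K2c^2U^3+\frac12U_z^2+U\Big(\big(\tfrac32-\mu\big)e^{-z}+\mu_*U_*+O(c)\Big)\Big)\eta^2\Big].
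\]
The nonlocal term is at most $C\|\sqrt m\,\eta\|_\rho\|\sqrt m\,cU\eta\|_\rho$. Now $(\frac32-\mu)e^{-z}+\mu_*U_*\ge\mu_*$, and $\frac12U_z^2+\mu_*U$ has a positive lower bound. Also $cU+c^2U^2\le\delta+C_\delta c^2U^3$ for every $\delta>0$. So the form is coercive on $L^2(\R^2;\cV)$ when $K$ is large.

\emph{Step 2. Existence and regularity.} Multiply \eqref{eta} by $mUU_*^3/U^3$. It takes the form
\[
mU_*^3\eta_x+\mathcal A(x,y)\eta=\tilde f,
\]
where $\mathcal A$ and all its derivatives are uniformly bounded operators from $\cV$ to $\cV'$. By Step 1 and Lions' form of the Lax--Milgram theorem \cite{Li}, there is a solution $\eta\in L^2(\R^2;\cV)$ for each $\tilde f\in L^2(\R^2;\cV')$. Mollification in $x$ justifies the energy identity. Hence the solution is unique and is bounded by $\tilde f$.

The coefficient of $\eta_x$ does not depend on $(x,y)$, so difference quotients give $\eta\in H^\infty(\R^2;\cV)$. Then
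\[
u=U\eta+U_z\int_0^z\eta\,dz'\in H^\infty(\R^2;e^{-\mu z}H^1_0)
\]
solves \eqref{Luu}, and the equation gives all higher derivatives in $z$. By uniqueness $u$ does not depend on $\mu$. Thus $u\in\cS$. The same argument solves \eqref{Lv}.
\end{proof}

\subsection{The approximate solution}

\begin{proof}[Proof of Proposition \ref{Papp}]
\emph{Step 1. An exact reformulation.} For $\ba\in-e^{-z}e_1+\cS^2$, define $\bb$ and $w^\circ$ by \eqref{BS} with $s_0=s-1$. Put
\[
\bu_h=e_1+\ba+\bb,\qquad w=w^\circ-1 .
\]
By \eqref{BS2}, $\bu$ is divergence free, $w|_{z=0}=-s$, and its vorticity is given by $\bz=\ba_z$ and $\xi=\nabla_h\times\ba$. It also has the required limit as $z\to\infty$. Take
\[
p=-e_1\cdot\bb-\frac12|\bb|^2-\frac{\e^2}2(w^2-1)-\e^2\nabla_h\cdot\ba+\e^2\int_z^\infty\ba\cdot\nabla_hw\,dz' .
\]
From \eqref{BS2} we get $\Delta_\e w=-\nabla_h\cdot\ba_z$ and $\Delta_\e\bb=-\e^2\nabla_h\nabla_h\cdot\ba$. It follows that the third component of $T_{\bu}\bu+\e^{-1}\nabla_\e p-\Delta_\e\bu$ vanishes, and that its horizontal part is
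\[
\mathcal F_\e(\ba)=T_{\bu}\ba+\ba\cdot\nabla_h\bb+\e^2\nabla_h\int_z^\infty\ba\cdot\nabla_hw\,dz'-\Delta_\e\ba .
\]
It remains to solve approximately
\begin{equation}\label{red}
\mathcal F_\e(\ba)=Fe_1+\e\mathbf G,\qquad e_1+(\ba+\bb)|_{z=0}=0 .
\end{equation}

\emph{Step 2. Expansion.} For $t\ge0$ we have $|e^{-t}-\sum_{j\le12}(-t)^j/j!|\le t^{13}$. So \eqref{BS} expresses $\bb$ and $w^\circ$ as polynomials in $\e$, with remainders $O(\e^{13})$. The coefficients and remainders grow at most polynomially in $z$, with values in $H^\infty(\R^2)$. By \eqref{BS2} the same holds for their $z$ derivatives. The leading terms are $\bb=0$ and $w=-s-\int_0^z\nabla_h\cdot\ba\,dz'$. In $\mathcal F_\e$, each occurrence of $\bb$ or $w^\circ$ is multiplied by $\ba$ or a derivative of $\ba$. Hence $\mathcal F_\e(\ba)$ has an expansion in $\cS^2$.

Take $\ba=\sum_{j=0}^{12}\e^j\ba_j$ with $\ba_0=(U-1)e_1$. Then \eqref{red} holds at order zero. At order $j\ge1$ it is problem \eqref{LPe} for $\ba_j$, with data in $\cS^2$ and $H^\infty(\R^2)^2$ determined by $\mathbf G$ and $\ba_0,\dots,\ba_{j-1}$. We solve these problems by Lemma \ref{LP}. The error in the first equation of \eqref{red} is then $O(\e^{13})$ in $\cS^2$. The error $\mathbf d(x,y)$ in the second is $O(\e^{13})$ in $H^\infty(\R^2)^2$.

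\emph{Step 3. The wall condition.} Take $\chi\in C_c^\infty([0,\infty))$ with $\chi(0)=0$ and $\chi'(0)=1$. Set
\[
\bbu_h=\bu_h-\chi'(z)\mathbf d,\qquad \bar w=w+\chi(z)\nabla_h\cdot\mathbf d,\qquad \bar p=p .
\]
Then $\bbu$ is divergence free and satisfies the boundary conditions exactly. The residual changes by $O(\e^{13})$ in $\cS^3$.

The Poisson maximal operator $g\mapsto\sup_{t>0}|e^{-t\Lambda}g|$ and the Riesz transforms are bounded on $L^2(\R^2)$. So \eqref{BS} and \eqref{BS2} show that $\e^{-1}\bb$ and $w^\circ$ are bounded in $\cB$. Together with the formulas for $\bz$ and $\xi$ in Step 1, this shows that $\bbu$ is admissible.
\end{proof}

\subsection{The Prandtl layer over a porous wall}

We use Crocco's transformation, as in \cite{OS}, in a logarithmic variable.

\begin{proof}[Proof of Proposition \ref{Ppr}]
Let $s-1$ be supported in $(-R,R)^2$, and put $\sigma(r)=1-e^{-r}$. We solve
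\begin{equation}\label{tau}
\sigma\tau_x/\tau^2=\tau_{rr}-\tau_r\quad(r>0),\qquad (\tau_r-\tau)|_{r=0}=-s,\qquad \tau=1\quad(x\le-R),
\end{equation}
with $y$ as a parameter. For $|y|\ge R$ the solution is $\tau=1$.

First replace $\sigma$ by $\sigma+\delta$, with $0<\delta\le1$. The problem is then uniformly parabolic while $\tau$ stays between positive constants, and the data are compatible to all orders. Classical theory \cite{LSU} gives a local solution, smooth in $(x,y)$, with $\tau-1\in H^\infty(\R_+)$. The following estimates are uniform in $\delta$ and $y$. They extend the solution to all $x$ and allow us to let $\delta\to0$. We keep writing $\sigma$ for $\sigma+\delta$, and set
\[
|g|_\sigma^2=\int_0^\infty\sigma g^2\,dr,\qquad |g|_*^2=\int_0^\infty g_r^2\,dr+g(0)^2 .
\]
Note that $|g|_\infty:=\sup_r|g|\le C(|g|_\sigma+|g|_*)$.

\emph{Step 1. Pointwise bounds.} The constant $\max s$ is a supersolution. Let $\psi$ be smooth, with $1\le\psi\le e^2$, equal to $e^r$ on $[0,1]$ and constant on $[2,\infty)$. Since $s\ge0$, the function $e^{-2-M(x+R)}\psi(r)$ is a subsolution when $M$ is large. For $x\ge R$, every constant in $(0,1]$ is a subsolution. Hence
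\[
0<\tau_0\le\tau\le\max s
\]
for some constant $\tau_0\le1$.

\emph{Step 2. First derivatives.} Let $\Gamma(\tau)=\log\tau+1/\tau-1$, which is comparable to $(\tau-1)^2$. Testing \eqref{tau} with $\tau-1$ gives
\[
\frac d{dx}\int\sigma\Gamma(\tau)\,dr+\int\tau_r^2\,dr+\frac12(\tau(0)-1)^2=(\tau(0)-1)(s-1).
\]
So $\iint\tau_r^2\,dr\,dx\le C$.

Let $m>0$ be smooth, equal to $e^{-r}$ on $[0,1]$ and constant on $[2,\infty)$. Testing with $m\tau_x$ gives
\[
\int\frac{\sigma m\tau_x^2}{\tau^2}\,dr+\frac12\frac d{dx}\Big(\int m\tau_r^2\,dr+(\tau(0)-s)^2\Big)=-\int(m'+m)\tau_r\tau_x\,dr-s_x(\tau(0)-s).
\]
Since $m'+m$ vanishes near $r=0$, we obtain $\int|\tau_x|_\sigma^2\,dx\le C$.

Order the derivatives $\p_x^i\p_y^j$, $i+j\ge1$, first by $j$ and then by $i$. Apply one of them, $\p^\gamma$, to \eqref{tau}, and test with $g=\p^\gamma\tau$. This gives
\begin{equation}\label{high}
\frac d{dx}|g/\tau|_\sigma^2+\frac12|g|_*^2\le C|\tau_x|_\infty|g|_\sigma^2+C|R_\gamma|_\sigma|g|_\sigma+C|\p^\gamma s|^2 .
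\end{equation}
Here $R_\gamma$ is a sum of products of earlier derivatives of $\tau$, of total order $\gamma+(1,0)$, with bounded coefficients.

For $g=\tau_x$ we have $R_\gamma=0$. The first term on the right is then at most $\frac14|g|_*^2+C|g|_\sigma^2(1+|g|_\sigma^2)$. Since $|g|_\sigma^2$ is integrable in $x$, Gronwall's inequality gives
\[
\sup_x|\tau_x|_\sigma^2+\int|\tau_x|_\infty^2\,dx\le C,\qquad\text{hence}\qquad \int_{-R}^x|\tau_x|_\infty\,dx'\le C\sqrt{x+R}.
\]

\emph{Step 3. Higher derivatives.} Call a quantity \emph{tame} if it is at most $Ce^{C\sqrt{x+R}}$. We show by induction that each $\p^\gamma\tau$ has a tame norm in $L^\infty_xL^2_\sigma\cap L^2_xL^\infty_r$ over $(-R,x)$.

If this holds for a derivative and for its $x$ derivative, then that derivative has a tame $L^\infty$ norm. So each factor in $R_\gamma$ has a tame $L^\infty$ norm, except possibly $\p^{\gamma-(1,0)}\tau$. This factor occurs at most three times in a product. Put one factor in $L^\infty_xL^2_\sigma$, up to two in $L^2_xL^\infty_r$, and the others in $L^\infty$. Then $R_\gamma$ has a tame norm in $L^1_xL^2_\sigma$, and \eqref{high} closes the induction.

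The identity $\tau_r=-\int_r^\infty e^{r-r'}\sigma\tau_x\tau^{-2}\,dr'$ and \eqref{tau} now give tame $L^\infty$ bounds for all derivatives in $(x,y,r)$.

\emph{Step 4. Decay.} For $x\ge R$, testing with $e^{-r}(\tau-1)$ gives
\[
\frac d{dx}\int\sigma e^{-r}\Gamma(\tau)\,dr+\int e^{-r}\tau_r^2\,dr+(\tau(0)-1)^2=0 .
\]
The last two terms control $\int e^{-r}(\tau-1)^2\,dr$. Hence $\int\sigma e^{-r}(\tau-1)^2\,dr$ decays exponentially in $x$.

Let $\delta\to0$. On unit cubes, interpolate this decay with the bounds of Steps 1 and 3. For every derivative $\p^\gamma$ in $(x,y,r)$ and every $\theta>0$, we find $a,C>0$ such that
\begin{equation}\label{dec}
|\p^\gamma(\tau-1)|\le Ce^{\theta r-a|x|}.
\end{equation}

\emph{Step 5. Physical variables.} Define $r(x,y,z)$ by $z=\int_0^rdr'/\tau$, and put
\[
U=1-e^{-r},\qquad W=\frac{U_{zz}-UU_x}{U_z}=\tau_r-\tau+\sigma z_x,
\]
where $z_x$ is taken at fixed $r$. By \eqref{tau}, $W|_{z=0}=-s$ and $W_r=e^{-r}z_x$. Therefore $W_z=U_zz_x=-U_x$. Thus $(U,0,W)$ solves \eqref{P} with $F=0$.

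We have $\tau_0z\le r\le Cz$, so $U\ge\tau_0U_*$. By \eqref{dec}, for every $\theta>0$ each derivative of $r-z$ is $O(e^{\theta z-a|x|})$ for some $a>0$, and it vanishes for $|y|\ge R$. Since
\[
U-U_*=(r-z)\int_0^1e^{-z-t(r-z)}\,dt,
\]
we conclude that $U-U_*\in\cS$ with $\mu_0=\min\{\tau_0,\frac12\}$.
\end{proof}

\end{document}
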